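\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rque}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\tJ}{{\tilde J}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Meromorphic continuation and functional equations of cuspidal Eisenstein series for Kac-Moody groups over global fields}
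\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split symmetrizable Kac-Moody group over a global field, and let $P$ be any parabolic subgroup with finite-dimensional Levi factor. We prove that the Eisenstein series induced from an arbitrary cusp form on this factor extend meromorphically to the part of their parameter space lying over the open Tits cone, and that they satisfy Langlands' functional equations. We deduce a continuation theorem for the series induced from arbitrary automorphic forms. The proof needs no measure on $G$ and no information on automorphic $L$-functions. It rests on a count of the rational chambers of the building of $G$: close to the dominant cone, their growth exponent is at most half of the one given by Godement's criterion.
\end{abstract}

\section{Introduction}
Let $G_0$ be a split reductive group over a global field $F$. Starting from a parabolic subgroup $P$ and a cusp form on its Levi factor, one builds automorphic forms on $G_0$ by summing over $P(F)\backslash G_0(F)$. These are the \textbf{cuspidal Eisenstein series} $E(f,\lambda)$. They converge when $\re\lambda$ is far inside the positive chamber. Langlands \cite{Lan,MW} proved that they are meromorphic functions of $\lambda$ and that
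\[E(f,\lambda)=E(M(w,\lambda)f,w\lambda),\]
where $w$ is an element of the Weyl group and $M(w,\lambda)$ is an intertwining operator. The spectral decomposition of automorphic forms and the Langlands-Shahidi method both start from this theorem.

Our goal is to prove it for Kac-Moody groups. For these groups the local theory is well advanced. Spherical and Iwahori-Hecke algebras were defined in \cite{BK11,BKP,GR,BGR}. Abdellatif and H\'ebert \cite{AH} completed the Iwahori-Hecke algebra so that its center becomes the spherical Hecke algebra (see also \cite{HM}), and they attached Hecke algebras to spherical faces. They also showed that no group topology makes a parahoric subgroup open and compact \cite[Th.\,3.1]{AH}. This points to the main difficulty of the global theory. The proofs of Langlands' theorem, including the recent one in \cite{BL}, depend on local compactness, which is missing here.

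The global theory was initiated by Garland for loop groups over $\mathbb Q$. He proved the convergence of the series attached to the Borel subgroup \cite{Gar06} and continued them by means of Maass-Selberg relations \cite{Gar07}. Convergence was extended to other global fields in \cite{Liu,LL}, and Kapranov \cite{Kap} found functional equations for a geometric analogue. For cusp forms on a maximal parabolic subgroup of a loop group, the series turn out to converge for all $\lambda$ \cite{BK13,GMP}. Outside the affine case, \cite{CLL17} treats rank two, \cite{CGLLM} proves convergence almost everywhere, and everywhere under a combinatorial hypothesis (see \cite{LLO} for function fields), and \cite{CLL22} obtains entire series for certain maximal parabolic subgroups. In these results on maximal parabolic subgroups there is no functional equation. To our knowledge, neither continuation nor functional equations had been established for cusp forms on the intermediate parabolic subgroups, even for loop groups.

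Let now $G$ be a split Kac-Moody group with symmetrizable matrix. Let $P_J$ be a standard parabolic subgroup whose Levi factor $L_J$ is finite-dimensional. The parameter $\lambda$ lies in the complexification of a real vector space $\fa_J^*$. We write $C_J$ for the positive chamber of $\fa_J^*$, and $\T_J$ for the intersection of $\fa_J^*$ with the interior of the Tits cone. The variable $g$ runs over the set $G(\A)^+$ of adelic points having a $G(F)$-translate whose Iwasawa component is interior to the Tits cone, as in \cite{CGLLM}. For a cuspidal representation $\pi$ of $L_J$, we define a space $V(J,\pi)$ of sections of the induced representation. It contains the bounded sections that are fixed by parahoric subgroups, and every cusp form in $\pi$ is the restriction of one of its elements. Precise definitions are in Section~\ref{secFramework}.

\begin{thm}\label{thmMain}
Let $F$ be a global field, let $\pi$ be a cuspidal automorphic representation of $L_J(\A)$ with unitary central character, and let $f\in V(J,\pi)$ and $g\in G(\A)^+$.
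\begin{enumerate}
\item The series $E(f,\lambda,g)$ converges absolutely for $\re\lambda\in\rho_J+C_J$.
\item It extends meromorphically to $\{\lambda\mid\re\lambda\in\T_J\}$. Its poles lie on a locally finite family of hyperplanes $\lambda(\beta^\vee)=\mathrm{const}$, where the $\beta^\vee$ are real coroots, and this family does not depend on $g$.
\item If $w\in W$ maps the simple roots of $L_J$ onto those of $L_{J'}$, then
\[E(f,\lambda,g)=E(M(w,\lambda)f,w\lambda,g).\]
\end{enumerate}
\end{thm}

When $G$ is reductive, $\T_J=\fa_J^*$ and this is Langlands' theorem, which our proof takes as an input. For a loop group, $\T_J$ is the half-space of positive level. The theorem applies to $E_{10}$ and $E_{11}$, and its first part removes the combinatorial hypothesis of \cite{CGLLM}. Corollary~\ref{corAll} extends the continuation to series induced from automorphic forms which are not cuspidal.

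A classical way to continue an Eisenstein series in several variables is to combine the rank one functional equations with Bochner's tube theorem (compare the appendices of \cite{Lan}). One reaches the convex hull of the Weyl translates of the domain of convergence. When the Weyl group is infinite, this hull is in general too small: for a loop group, it lies above the level given by the dual Coxeter number. What prevents further progress is the part of the series indexed by cosets close to the dominant cone, where no reflection helps. We show that this part converges absolutely far beyond Godement's range (Theorem~\ref{thmCount}). A Gaussian decomposition then allows us to treat it separately from the rest (Proposition~\ref{propPrinciple}). Each use of this decomposition, followed by Bochner's theorem, enlarges the domain a little, and iterating fills the chamber. We never normalize the series by $L$-functions. This matters, since for non-generic cusp forms on exceptional groups the $L$-functions occurring in $M(w,\lambda)$ are poorly understood.

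Section~\ref{secFramework} sets up the notation and defines the series. Section~\ref{secCount} contains the counting theorem, and Section~\ref{secPrinciple} the continuation principle, which can be read independently. Section~\ref{secEis} combines them to prove Theorem~\ref{thmMain}.

\begin{rque}
We work with minimal Kac-Moody groups, but we only use their Bruhat, Iwasawa and Levi decompositions. The local groups may therefore be replaced by the positive completions considered in \cite{Gar06,CGLLM}.
\end{rque}

\section{Kac-Moody groups over global fields: general framework}\label{secFramework}

\subsection{Root generating system and Tits cones}
We fix a root generating system $\mathcal S=(A,X,Y,(\alpha_i)_{i\in I},(\alpha_i^\vee)_{i\in I})$ as in \cite[\S2.1]{AH}. In particular the simple roots are linearly independent, and so are the simple coroots. We assume that $A$ is symmetrizable. Set $\fa=Y\otimes\R$ and fix a Euclidean norm $\|\cdot\|$ on it. Let $W=\langle r_i\rangle$ be the Weyl group, $\Phi=\Phi_+\sqcup\Phi_-$ the set of real roots, and $\Inv(w)=\Phi_+\cap w^{-1}\Phi_-$. Choose $\rho\in\fa^*$ with $\rho(\alpha_i^\vee)=1$ for all $i$, and set
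\[\Gamma=\sum_{i\in I}\R_+\alpha_i^\vee .\]
We write $v_i$ for the coordinates of $v\in\Gamma$. There are numbers $\varepsilon_i>0$ and a $W$-invariant symmetric bilinear form on $\fa$ such that $(\alpha_i^\vee,x)=\varepsilon_i\alpha_i(x)$. For $\beta\in\Phi$ we then have $(\beta^\vee,\beta^\vee)>0$ and $2(\beta^\vee,x)=(\beta^\vee,\beta^\vee)\beta(x)$.

The \textbf{Tits cones} $\T\subset\fa$ and $\T^*\subset\fa^*$ are the unions of the $W$-translates of the closed dominant chambers. We use the following facts \cite[Prop.\,3.12]{Kac}, which also hold for $\T^*$. The cone $\T$ is convex. Its interior $\mathring\T$ consists of its points with finite stabilizer, and the walls are locally finite there. If $x\in\T$, only finitely many $\beta\in\Phi_+$ satisfy $\beta(x)<0$, and the dominant conjugate $x^{++}$ of $x$ satisfies $x^{++}-wx\in\Gamma$ for all $w\in W$.

\subsection{Spherical subsets and elementary moves}\label{subMoves}
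A subset $J\subset I$ is \textbf{spherical} if $W_J=\langle r_j\mid j\in J\rangle$ is finite. Equivalently, the form is positive definite on the span $\fa^J$ of the $\alpha_j^\vee$, $j\in J$. In this case $\fa$ is the orthogonal direct sum of $\fa_J=\bigcap_{j\in J}\ker\alpha_j$ and $\fa^J$, and we write $x=x_J+x^J$. We view $\fa_J^*$ as the space of linear forms vanishing on $\fa^J$. We have $\rho=\rho_J+\rho^J$, where $\rho_J\in\fa_J^*$ and $\rho^J$ is half the sum of the positive roots of $J$. Note that $\rho_J(\alpha_i^\vee)\geq1$ for $i\notin J$. Set
\[C_J=\{\lambda\in\fa_J^*\mid\lambda(\alpha_i^\vee)>0\ \text{for all }i\notin J\},\qquad \T_J=\fa_J^*\cap\mathring\T^* .\]
The \textbf{tube} over $\Omega\subset\fa_J^*$ is the set of $\lambda\in\fa_{J,\C}^*$ with $\re\lambda\in\Omega$.

We say that $i\notin J$ is \textbf{admissible} for $J$ if $\tJ=J\cup\{i\}$ is spherical. The corresponding \textbf{elementary move} is $w=w_0^{\tJ}w_0^J$, where $w_0$ stands for the longest element (see \cite{BH}). It maps the simple roots of $J$ onto those of a subset $J'\subset\tJ$. Set $\varpi_i=\rho_J-\rho_\tJ$. On $\fa_J$, this form is a positive multiple of $\alpha_i$. Every $\lambda\in\fa_{J,\C}^*$ can be written
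\[\lambda=\tilde\lambda+s\varpi_i,\qquad\tilde\lambda\in\fa_{\tJ,\C}^*,\]
and $s$ is a fixed positive multiple of $\lambda(\alpha_i^\vee)$. The move fixes $\tilde\lambda$ and sends $\varpi_i$ to $-(\rho_{J'}-\rho_\tJ)$. Hence
\begin{equation}\label{eqRho}
w^{-1}\rho_{J'}=\rho_J-2\varpi_i ,
\end{equation}
and $C_J$ and $w^{-1}C_{J'}$ lie on the two sides of their common facet $C_\tJ$.

A \textbf{cell} of $\T_J$ is a cone $w^{-1}C_{J'}$, where $w$ is now a product of successive elementary moves leading from $J$ to $J'$. Cells are vectorial faces, so two of them are equal or disjoint.

\begin{lemma}\label{lemCells}
The union of the cells is dense in $\T_J$. Every $w\in W$ which maps the simple roots of $J$ onto those of some $J'\subset I$ is a product of successive elementary moves.
\end{lemma}
\begin{proof}
A generic segment in $\T_J$ starting in $C_J$ crosses finitely many walls. If it leaves $C_J$, it does so through a facet $C_{J\cup\{i\}}$. This facet lies in $\mathring\T^*$, so $i$ is admissible and the segment enters another cell. Applying the move and repeating the argument gives the first claim. For $w$ as in the second claim, $w^{-1}C_{J'}$ is a vectorial face which is open in $\T_J$, hence it is a cell $w_1^{-1}C_{J'}$. Then $ww_1^{-1}$ lies in $W_{J'}$ and permutes the simple roots of $J'$, so $w=w_1$.
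\end{proof}

\subsection{The adelic group}
Let $G$ be the Kac-Moody group functor attached to $\mathcal S$ by Tits \cite{Tits}, with torus $T$ and Borel subgroup $B=TU$. For $J$ spherical, the standard parabolic subgroup has a Levi decomposition $P_J=L_J\ltimes U_J$ over every field, and $L_J$ is a split reductive group with maximal torus $T$ \cite{Remy}.

Let $F$ be a global field with ring of adeles $\A$. For a place $\p$, let $K_\p\subset G(F_\p)$ be the subgroup generated by the standard maximal compact subgroups of the $L_J(F_\p)$. It fixes the origin of the masure if $\p$ is finite, and it lies in the compact form if $\p$ is infinite. Induction on Bruhat cells gives the Iwasawa decomposition $G(F_\p)=U(F_\p)T(F_\p)K_\p$. The component in $T(F_\p)$ is unique modulo the maximal compact subgroup, by \cite{Rou} at finite places and by \cite{KP,DGH} at infinite ones.

Let $G(\A)$ be the restricted product of the $G(F_\p)$ with respect to the $K_\p$. It contains $G(F)$ and $K=\prod_\p K_\p$. Set $U_J(\A)=G(\A)\cap\prod_\p U_J(F_\p)$, and let $K_J\subset K$ be the standard maximal compact subgroup of $L_J(\A)$. Define $H:G(\A)\to\fa$ by
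\[\chi(H(utk))=\log|\chi(t)|_\A\qquad(\chi\in X).\]
This map is left invariant under $B(F)$. We have $G(\A)=U_J(\A)L_J(\A)K$ and $H(nlk)=H(l)$. If $nl\in K$, with $n\in U_J(\A)$ and $l\in L_J(\A)$, then $H(l'l)=H(l')$ for all $l'\in L_J(\A)$, and the Cartan decomposition of $L_J$ shows that $l\in K_J$. Finally set
\[G(\A)^+=G(F)\cdot\{g\in G(\A)\mid H(g)\in\mathring\T\}.\]

\subsection{Sections and Eisenstein series}
The group $K$ is not compact, so we need a substitute for $K$-finite functions. Let $\RR$ be the largest space of bounded functions on $K$ which is stable under left translations, and on which every $K_J$ ($J$ spherical) acts locally finitely and continuously. It is an algebra. It contains all bounded functions that are right invariant under parahoric subgroups at finitely many finite places and under $K_\p$ elsewhere. Indeed, such functions are invariant under a normal subgroup of $K$ which meets each $K_J$ in an open subgroup.

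Let $\pi$ be a cuspidal automorphic representation of $L_J(\A)$ with unitary central character, and let $\AAA_\pi$ be the space of $K_J$-finite cusp forms of type $\pi$.

\begin{defn}\label{defSection}
The space $V(J,\pi)$ of \textbf{sections} consists of the functions $f:G(\A)\to\C$ for which there are finitely many $\varphi_j\in\AAA_\pi$ and $b_j\in\RR$ with
\begin{equation}\label{eqSection}
f(nlk)=\sum_j\varphi_j(l)b_j(k)\qquad(n\in U_J(\A),\ l\in L_J(\A),\ k\in K).
\end{equation}
For $\lambda\in\fa_{J,\C}^*$, the \textbf{Eisenstein series} of $f$ is
\[E(f,\lambda,g)=\sum_{\gamma\in P_J(F)\backslash G(F)}f(\gamma g)\,e^{(\lambda+\rho_J)(H(\gamma g))}.\]
\end{defn}

Sections are bounded. If $\varphi$ is a $K_J$-finite function on $L_J(\A)$ and if $b\in\RR$ is left invariant under $K\cap U_J(\A)$, then
\begin{equation}\label{eqBracket}
[\varphi,b](nlk)=\int_{K_J}\varphi(l\kappa^{-1})\,b(\kappa k)\,d\kappa
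\end{equation}
is a well-defined function on $G(\A)$. It is a section when $\varphi\in\AAA_\pi$.

\begin{rque}
Every $\varphi\in\AAA_\pi$ is the restriction of a section. To see this, let $N$ be a finite sum of integrable highest weight modules whose highest weights generate $X$, with its standard integral form. The $L_J$-submodule $N_J$ generated by the highest weight vectors is faithful and is fixed by $U_J$. At an infinite place, $K_\p$ acts unitarily on $N$ \cite[Th.\,11.7]{Kac}, and we take the matrix coefficients $k\mapsto\langle k^{-1}\xi,\eta\rangle$ with $\xi\in N_J$, together with their conjugates. At a finite place, we take the bounded functions of the class of $k^{-1}\xi$ modulo a power of $\p$, for $\xi\in N_J$ integral. All these functions lie in $\RR$ and are left invariant under $K\cap U_J(\A)$. Their restrictions to $K_J$ generate the algebra of $K_J$-finite functions. Write $\varphi(l\kappa)=\sum\varphi_j(l)c_j(\kappa)$ and extend each $c_j$ to some $b_j$ in this way. Then $\sum[\varphi_j,b_j]$ restricts to $\varphi$.
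\end{rque}

The series is left invariant under $G(F)$. \textbf{From now on, we fix $g$ with $H_0=H(g)\in\mathring\T$}, and we set $H_1=H_0^{++}$. Constants written $C_g$, or implied by $\ll$, may depend on $g$. Constants written $C$ do not. Both may change from line to line.

\section{Counting rational chambers}\label{secCount}

\subsection{Statement of the result and idea of the proof}
Let $\Delta=B(F)\backslash G(F)$ be the set of chambers of the building of $G(F)$. For $x\in\Delta$, set
\[H(x)=H(xg),\qquad v(x)=H_1-H(x).\]

\begin{thm}\label{thmCount}
\begin{enumerate}
\item For all $x\in\Delta$ we have $v(x)\in\Gamma$. There is a constant $c_g$ such that, for all $x$,
\[q(x):=(v(x),v(x))-2(H_1,v(x))+c_g\geq1 .\]
\item There is $\Lambda>0$, independent of $g$, such that for all $\epsilon>0$,
\[\sum_{x\in\Delta}e^{-(2+\epsilon)\rho(v(x))}<\infty\qquad\text{and}\qquad\sum_{x\in\Delta}e^{-(1+\epsilon)\rho(v(x))-\Lambda\sqrt{q(x)}}<\infty .\]
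\end{enumerate}
\end{thm}

The first sum is Godement's criterion. The second one says that the exponent drops from $2$ to $1$ in the directions where $(v,v)$ is small compared with $\rho(v)^2$. Note that $q(x)$ differs from $(H(x),H(x))$ by a constant, and that $(H_1,v)\geq0$ on $\Gamma$.

The proof follows the classical reduction algorithm. If $H(x)$ is far from being dominant, we replace $x$ by a reduced chamber in one of its panels. This turns $\Delta$ into a forest. The first part of the theorem implies that this forest has finitely many roots. We then check that, in both sums, the children of a chamber weigh at most half as much as their parent.

\subsection{Panels}
For $J$ spherical and $\gamma\in G(F)$, write $\gamma g=nlk$ with $l\in L_J(\A)$. The chambers of the coset $P_J(F)\gamma$ are indexed by $\gamma'\in(B\cap L_J)(F)\backslash L_J(F)$, and $H(\gamma'\gamma g)=H(\gamma'l)$. So the projection $H(x)_J$ is constant on this coset. By reduction theory for $L_J$ \cite[I.2.1]{MW}, there is $C_0>0$ such that every such coset contains a chamber $x$ with
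\[\alpha_j(H(x))\geq-C_0\qquad\text{for all }j\in J .\]
We call such a chamber \textbf{$J$-reduced}. For $J=\{i\}$, the cosets are the \textbf{$i$-panels}. On an $i$-panel we set $t(x)=\alpha_i(H(x))/2$, so that $H(x)-t(x)\alpha_i^\vee$ is constant.

\begin{lemma}\label{lemPanel}
\begin{enumerate}
\item If $x\neq x'$ lie in the same $i$-panel, then $n(x,x'):=-t(x)-t(x')\geq0$.
\item For $\sigma>1$ there is $C_\sigma$ such that, for every $\{i\}$-reduced chamber $x^+$,
\[\sum_{x\neq x^+}e^{t(x)-t(x^+)-\sigma n(x,x^+)}\leq C_\sigma ,\]
where $x$ runs over the $i$-panel of $x^+$. In particular, a panel contains only finitely many chambers with $t(x)$ above a given bound.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims only involve the image of $l$ in $\mathrm{PGL}_2(\A)$. Chambers correspond to lines $F\xi\subset F^2$, and $t(x)=\frac12\log|\det l|_\A-\log\|\xi l\|_\A$ for the standard adelic norm. The first claim follows from Hadamard's inequality and the product formula. The sum $\sum_xe^{(1+\sigma)t(x)}$ is the spherical Eisenstein series of $\mathrm{PGL}_2$. Its constant term is $e^{(1+\sigma)t(x^+)}+c(\sigma)e^{(1-\sigma)t(x^+)}$, and the remainder is rapidly decreasing on a Siegel set. Hence $\sum_{x\neq x^+}e^{(1+\sigma)t(x)}\leq C_\sigma e^{(1-\sigma)t(x^+)}$, which is the second claim.
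\end{proof}

\subsection{A quadratic inequality}
Formula \eqref{eqGallery} below is well known, see for instance \cite{Gar07,GMP,CLL22}. The inequality we deduce from it resembles the one satisfied by the weights of an integrable module \cite[Prop.\,11.4]{Kac}. For loop groups, it is close to the Iwasawa inequalities of \cite{GMP}.

\begin{lemma}\label{lemQuadratic}
Part (1) of Theorem~\ref{thmCount} holds. For each $N$, only finitely many $x\in\Delta$ satisfy $\rho(v(x))\leq N$.
\end{lemma}
\begin{proof}
Let $x$ belong to the Bruhat cell of $w$, and let $w=r_{i_\ell}\cdots r_{i_1}$ be a reduced word. There is a gallery $B(F)=x_0,x_1,\dots,x_\ell=x$ in which $x_{k-1}$ and $x_k$ are distinct chambers of an $i_k$-panel. With $n_k=n(x_{k-1},x_k)\geq0$, we have $H(x_k)=r_{i_k}(H(x_{k-1})+n_k\alpha_{i_k}^\vee)$. Therefore
\begin{equation}\label{eqGallery}
H(x)=w(H_0+\nu),\qquad\nu=\sum_kn_k\beta_k^\vee ,
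\end{equation}
where the roots $\beta_k=r_{i_1}\cdots r_{i_{k-1}}\alpha_{i_k}$ enumerate $\Inv(w)$. So $v(x)$ is the sum of $H_1-wH_0$ and of the vectors $n_k(-w\beta_k^\vee)$, all of which lie in $\Gamma$.

Suppose that $\rho(v(x))\leq N$. Then $n_k\leq N$ and $\rho(H_1-wH_0)\leq N$. For $u\in W$ we have $\rho(H_1-uH_1)=\sum_{\beta\in\Inv(u)}\beta(H_1)$. This tends to infinity with $\ell(u)$, because the stabilizer of $H_1$ is finite. Hence there are finitely many possible $w$. For each of them, Lemma~\ref{lemPanel} leaves finitely many choices at each step of the gallery.

It remains to bound $(H(x),H(x))$ from below. Among all the expressions $\nu=\sum_{\beta\in\Inv(w)}m_\beta\beta^\vee$ with $m_\beta\geq0$, choose one with $\sum m_\beta$ minimal. Suppose that $m_\beta,m_\gamma>0$ and $(\beta^\vee,\gamma^\vee)<0$. Then $r_\gamma\beta^\vee=\beta^\vee+a\gamma^\vee$ with $a>0$. This real coroot is positive and $w$ makes it negative, so $r_\gamma\beta\in\Inv(w)$. Replacing a small multiple of $\beta^\vee+a\gamma^\vee$ by the same multiple of this single coroot lowers $\sum m_\beta$, which is absurd. So the coroots which occur have pairwise non-negative products, and
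\begin{align*}
(H(x),H(x))-(H_0,H_0)&=2(H_0,\nu)+(\nu,\nu)\geq\sum_\beta(\beta^\vee,\beta^\vee)\bigl(m_\beta\beta(H_0)+m_\beta^2\bigr)\\
&\geq-\frac14\sum_{\beta\in\Phi_+,\ \beta(H_0)<0}(\beta^\vee,\beta^\vee)\beta(H_0)^2 .
\end{align*}
The last sum is finite and does not depend on $x$.
\end{proof}

For $x\in\Delta$, set $y(x)=\max_{i\in I}\bigl(-\alpha_i(H(x))/2\bigr)$.

\begin{lemma}\label{lemSiegel}
There is $C_1$, independent of $g$, such that $\sqrt{q(x)}\leq C_1y(x)$ as soon as $y(x)$ is large enough. For each $c$, only finitely many $x\in\Delta$ satisfy $y(x)\leq c$.
\end{lemma}
\begin{proof}
The polyhedron $\{v\in\Gamma\mid\alpha_i(v)\leq1\text{ for all }i\}$ is the sum of a polytope contained in $\Gamma$ and of the cone $\{z\in\Gamma\mid\alpha_i(z)\leq0\text{ for all }i\}$. Let $p>0$, and let $v\in\Gamma$ satisfy $\alpha_i(v)\leq p$ for all $i$. Then $v=e+z$ with $z$ in this cone, $e\in\Gamma$ and $\|e\|\leq Cp$. Since $(z,\cdot)\leq0$ on $\Gamma$, we get
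\begin{equation}\label{eqUpper}
(v,v)\leq(e,e)\leq Cp^2 .
\end{equation}
For $v=v(x)$ we have $\alpha_i(v)\leq2y(x)+C_g$ and $q(x)\leq(v,v)+c_g$. This gives the first claim.

Suppose now that $y(x)\leq c$. By \eqref{eqUpper} and $q(x)\geq1$, the number $(H_1,v)=\sum_i\varepsilon_i\alpha_i(H_1)v_i$ is bounded. Let $J=\{j\mid\alpha_j(H_1)=0\}$, which is spherical. Then $v_i$ is bounded for $i\notin J$, and hence so is $\rho_J(v)$. As $\rho^J$ is a non-negative combination of simple roots, $\rho^J(v)$ is bounded from above. So $\rho(v)$ is bounded and Lemma~\ref{lemQuadratic} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thmCount}}
Only part (2) is left. Let $c\geq2C_0$ be large. For each $x$ with $y=y(x)>c$, choose $i$ with $\alpha_i(H(x))=-2y$, and choose an $\{i\}$-reduced chamber $x^+$ in the $i$-panel of $x$. We call $x^+$ the parent of $x$. Set
\[u=t(x^+)-t(x)=y+t(x^+)\geq y/2,\qquad n=n(x,x^+)=y-t(x^+)\geq0 .\]
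Then $\rho(v(x))=\rho(v(x^+))+u$, and $n\leq u+C_0$. As $(\alpha_i^\vee,\alpha_i^\vee)=2\varepsilon_i$, we also have
\[q(x)-q(x^+)=2\varepsilon_i\bigl(y^2-t(x^+)^2\bigr)=2\varepsilon_iun\geq\varepsilon_iyn .\]
By Lemma~\ref{lemSiegel},
\[\sqrt{q(x)}-\sqrt{q(x^+)}\geq\frac{q(x)-q(x^+)}{2\sqrt{q(x)}}\geq\frac{\varepsilon_i}{2C_1}\,n .\]
Take $\Lambda=4C_1/\min_i\varepsilon_i$. We may assume that $\epsilon\leq1$. Let $\omega(x)$ be the general term of either of the two series, and set $\sigma=1+\epsilon/2$. For the first series we use $n\leq u+C_0$, and for the second one the last inequality. In both cases,
\[\omega(x)\leq e^{2C_0}e^{-\epsilon u/2}\,e^{-u-\sigma n}\,\omega(x^+).\]
Since $u\geq c/2$, Lemma~\ref{lemPanel} shows that the children of a given chamber $x^+$ have total weight at most $|I|C_\sigma e^{2C_0-\epsilon c/4}\omega(x^+)$. For $c$ large, this is at most $\omega(x^+)/2$.

Let $S_N$ be the sum of the $\omega(x)$ with $\rho(v(x))\leq N$. It is finite by Lemma~\ref{lemQuadratic}. Passing to the parent lowers $\rho(v)$, so
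\[S_N\leq\sum_{y(x)\leq c}\omega(x)+\frac12S_N .\]
The sum on the right is finite by Lemma~\ref{lemSiegel}. Hence $S_N$ is bounded.\qed

\section{A continuation principle for Laplace transforms}\label{secPrinciple}
In this section, $\mathcal V$ is a Euclidean space of dimension $r$, $\Gamma\subset\mathcal V$ is a closed convex cone, and $\rho\in\mathcal V^*$ is positive on $\Gamma\setminus\{0\}$. For $m>0$, set
\[D_m=\{\lambda\in\mathcal V^*\mid\lambda(v)>m\rho(v)\text{ for all }v\in\Gamma\setminus\{0\}\}.\]
An \textbf{exponential polynomial} is a finite sum of functions $p(\lambda)e^{\lambda(u)}$, where $p$ is a polynomial and $u\in\mathcal V$.

Let $a$ be a complex Radon measure on $\Gamma$ whose Laplace transform $\hat a(\lambda)=\int e^{-\lambda(v)}a(dv)$ converges absolutely on the tube over $D_M$. The next result continues $\hat a$ by using absolute convergence in some directions and a known continuation in the others. It makes no assumption on the growth of this continuation. The Gaussian decomposition in the proof is the one used to study analytic wave front sets, see \cite[\S9.6]{Hor83}.

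\begin{prop}\label{propPrinciple}
Let $0<m\leq M$. Let $\Pi$ be an exponential polynomial, $\Sigma\subset\mathcal V$ an open cone, and $\Omega\subset\mathcal V^*$ a convex open set containing $D_M$. Assume that:
\begin{enumerate}
\item $\int_\Sigma e^{-m\rho(v)}|a|(dv)<\infty$;
\item $\Pi\hat a$ extends holomorphically to the tube over $\Omega$;
\item for each non-zero $v\in\Gamma\setminus\Sigma$, there is $\mu\in\Omega$ with $\mu(v)<m\rho(v)$.
\end{enumerate}
Then $\Pi\hat a$ extends holomorphically to the tube over $D_m$.
\end{prop}

\begin{proof}
Let $O$ be a convex open set which is relatively compact in the tube over $D_m$ and meets the tube over $D_M$. It is enough to extend $\Pi\hat a$ to each such $O$. Fix $\mu_0\in D_M$. The function $\Pi\hat a$ is the Laplace transform of a distribution $b$, which is a finite linear combination of translates of derivatives of $a$. Let $G_t(x)=(4\pi t)^{-r/2}e^{-\|x\|^2/4t}$ be the heat kernel, and let $\kappa>0$ be a small number to be chosen. For $T\geq1$, set
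\[I(\lambda,u,t)=\bigl\langle b(x),e^{-\lambda(x)}G_t(x-u)\bigr\rangle,\qquad \Psi_T(\lambda)=\int_{\|u\|\leq T}I(\lambda,u,\kappa T)\,du .\]
These are entire functions of $\lambda$. The function $x\mapsto\int_{\|u\|\leq T}G_{\kappa T}(x-u)\,du$ tends to $1$ as $T\to\infty$, its derivatives tend to $0$, and each of them is uniformly bounded. So $\Psi_T\to\Pi\hat a$ on the tube over $D_M$. By the heat equation and the divergence theorem,
\[\frac{\partial\Psi_T}{\partial T}(\lambda)=\int_{\|u\|=T}(I+\kappa\,\partial_\nu I)(\lambda,u,\kappa T)\,d\sigma(u),\]
where $\partial_\nu$ is the normal derivative in $u$. It is therefore enough to prove that $I$ and $\nabla_uI$ decrease exponentially in $T$ for $\|u\|=T$ and $t=\kappa T$, uniformly for $\lambda\in O$. We treat $I$. Derivatives only bring polynomial factors, which do not affect the estimates.

Let $Z$ be the compact set of unit vectors in $\Gamma\setminus\Sigma$. By (3) and compactness, there are $c,\eta\in(0,1)$ and a finite set $\mathcal M\subset\Omega$ with the following property. For every unit vector $\omega$ at distance less than $\eta$ from $Z$, there is $\mu\in\mathcal M$ such that $(\mu-\re\lambda)(\omega)\leq-2c$ for all $\lambda\in O$. Decreasing $c$, we also have $\re\lambda(x)\geq m\rho(x)+c\|x\|$ for $x\in\Gamma$ and $\lambda\in O$.

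\emph{First case: $u/T$ is at distance at least $\eta$ from $Z$.} We estimate $I$ directly. By (1), the restriction of $a$ to $\Sigma$ contributes, up to polynomial factors, at most
\[\sup_x\exp\Bigl(-c\|x\|-\frac{\|x-u\|^2}{5\kappa T}\Bigr).\]
This decreases exponentially, because $\|x\|\geq T/2$ or $\|x-u\|\geq T/2$. On $\Gamma\setminus\Sigma$ we have $\|x-u\|\geq\eta T/2$. Since $\int e^{-\mu_0}|a|<\infty$, this part contributes, up to polynomial factors, at most
\[\sup_{\varrho\geq\eta T/2}\exp\Bigl(C(T+\varrho)-\frac{\varrho^2}{5\kappa T}\Bigr),\]
with $C$ independent of $\kappa$. This is $O(e^{-T})$ if $\kappa$ is small. (Writing $5$ instead of $4$ absorbs the translations occurring in $b$.)

\emph{Second case: $u/T$ is at distance less than $\eta$ from $Z$.} Choose $\mu\in\mathcal M$ as above for $\omega=u/T$. For $\zeta\in\mathcal V^*_\C$, write $\zeta^2$ for the complex bilinear extension of $\|\zeta\|^2$. Fourier inversion gives
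\[I(\lambda,u,\kappa T)=\frac1{(2\pi i)^r}\int_{\re\xi=\mu_0}(\Pi\hat a)(\xi)\,e^{(\xi-\lambda)(u)+\kappa T(\xi-\lambda)^2}\,d\xi .\]
By (2) and Stokes' theorem, we may replace the part $\|\im\xi\|\leq R$ of the contour by the union of
\[\{\re\xi=\mu,\ \|\im\xi\|\leq R\}\qquad\text{and}\qquad\{\re\xi\in[\mu_0,\mu],\ \|\im\xi\|=R\}.\]
On these two compact sets $\Pi\hat a$ is bounded, and on $\re\xi=\mu_0$ it grows polynomially. On the whole new contour,
\[\re(\xi-\lambda)^2\leq C-\|\im(\xi-\lambda)\|^2\qquad\text{and}\qquad\re(\xi-\lambda)(u)\leq CT ,\]
with $C$ independent of $\kappa$ and $R$. Take $\kappa\leq c/C$. On the first set the integrand is then $O(e^{-2cT+cT})$. The rest of the contour lies in $\|\im\xi\|\geq R$, and it contributes $O(e^{-T})$ once $R$ is large in terms of $\kappa$.
\end{proof}

\section{Eisenstein series}\label{secEis}

\subsection{Absolute convergence}
Let $f\in V(J,\pi)$. In each coset of $P_J(F)\backslash G(F)$, choose a $J$-reduced chamber $x$. For such a chamber $\rho^J(v(x))\leq C_g$, hence
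\begin{equation}\label{eqHeight}
\rho(v(x))\leq\rho_J(v(x))+C_g .
\end{equation}
Let $\Gamma_J$ be the projection of $\Gamma$ to $\fa_J$. Consider the measure on $\Gamma_J$ given by
\[a_f=\sum_xf(xg)\,e^{-\rho_J(v(x))}\,\delta_{v(x)_J},\qquad\text{so that}\qquad E(f,\lambda,g)=e^{(\lambda+\rho_J)(H_1)}\,\hat a_f(\lambda).\]
As $f$ is bounded, \eqref{eqHeight} and the first series of Theorem~\ref{thmCount} give $\int e^{-(1+\epsilon)\rho_J}|a_f|<\infty$ for all $\epsilon>0$. This proves part (1) of Theorem~\ref{thmMain}.

For $0<\delta<1$, define the open cone
\[\Sigma_\delta=\{v\in\fa_J\mid\varpi_i(v)<\delta\rho_J(v)\text{ for all }i\text{ admissible for }J\}.\]

\begin{prop}\label{propCone}
There is a constant $C_2$, independent of $J$, $\pi$, $f$, $g$ and $\delta$, such that $\int_{\Sigma_\delta}e^{-m\rho_J}|a_f|<\infty$ for all $m\geq C_2\sqrt\delta$.
\end{prop}
\begin{proof}
Let $v=v(x)$ with $v_J\in\Sigma_\delta$. We have $(v_J,v_J)=\sum_{i\notin J}\varepsilon_iv_i\alpha_i(v_J)$. If $i$ is admissible, then $\alpha_i(v_J)\leq C\delta\rho_J(v)$.

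Suppose that $i\notin J$ is not admissible. We claim that $\alpha_i(v_J)\leq0$. For $k\notin J$, set $\omega_k=(\alpha_k^\vee)_J$, so that $v_J=\sum_{k\notin J}v_k\omega_k$. The inverse of a Cartan matrix of finite type has non-negative entries, so $\omega_k-\alpha_k^\vee$ is a non-negative combination of the $\alpha_j^\vee$, $j\in J$. Hence $\alpha_i(\omega_k)\leq0$ for $k\neq i$. Moreover $\varepsilon_i\alpha_i(\omega_i)=(\omega_i,\omega_i)\leq0$, since otherwise the form would be positive definite on $\fa^J\oplus\R\alpha_i^\vee$. This proves the claim.

It follows that $(v_J,v_J)\leq C\delta\rho_J(v)^2$. As $q(x)\leq(v_J,v_J)+(v^J,v^J)+c_g$, we get
\[\Lambda\sqrt{q(x)}\leq C_3\sqrt\delta\,\rho_J(v)+C_3\|v^J\|+C_g\]
for some $C_3$ depending only on the root system, the form and the norm. Cusp forms are rapidly decreasing on Siegel sets \cite[I.2]{MW}. Since $x$ is $J$-reduced, \eqref{eqSection} gives $|f(xg)|\ll e^{-C_3\|v^J\|}$. For $m\geq(C_3+1)\sqrt\delta$, we deduce from \eqref{eqHeight} that
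\[|f(xg)|\,e^{-(1+m)\rho_J(v)}\ll e^{-(1+\sqrt\delta)\rho(v)-\Lambda\sqrt{q(x)}} .\]
The right-hand side is summable by Theorem~\ref{thmCount}.
\end{proof}

\subsection{Crossing one wall}
Let $J\subset\tJ$ be spherical, and set $L=L_\tJ$. Let $\AAA^L(\pi)$ be the space of $K_\tJ$-finite functions $\varphi$ on $L(\A)$ which are left invariant under $(U_J\cap L)(\A)$ and such that $l\mapsto\varphi(l\kappa)$ lies in $\AAA_\pi$ for all $\kappa\in K_\tJ$. For $\mu\in\fa_{J,\C}^*$, set
\[E^L(\varphi,\mu,l)=\sum_{\gamma\in(P_J\cap L)(F)\backslash L(F)}\varphi(\gamma l)\,e^{(\mu+\rho_J-\rho_\tJ)(H(\gamma l))}.\]
We use the following classical results on the reductive group $L$.

\begin{thm}[{\cite{Lan}, \cite[I.4 and IV.1]{MW}}]\label{thmLanglands}
Let $\varphi\in\AAA^L(\pi)$.
\begin{enumerate}
\item The series $E^L(\varphi,\mu,l)$ extends meromorphically to $\fa_{J,\C}^*$, with poles on a locally finite family of hyperplanes independent of $l$. Let $O$ be an open set with bounded real part, and let $d$ be a holomorphic function on $O$ such that $dE^L$ is holomorphic. Then on a Siegel set,
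\[|d(\mu)E^L(\varphi,\mu,l)|\leq C(\mu)\,e^{C_O\|H(l)\|},\]
where $C(\mu)$ is locally bounded and $C_O$ depends only on a bound for the real part of $O$.
\item Let $\tJ=J\cup\{i\}$, with elementary move $w$ from $J$ to $J'$. The standard intertwining integral $M(s)\varphi$, convergent for $\re s>1$, extends to a meromorphic function with values in a finite-dimensional subspace of $\AAA^L(w\pi)$, and
\[E^L(\varphi,s\varpi_i,l)=E^L(M(s)\varphi,sw\varpi_i,l).\]
If $F$ is a number field, $E^L(\varphi,s\varpi_i)$ and $M(s)\varphi$ have finitely many poles with $\re s>0$. If $F$ is a function field, they are rational functions of $e^{-as}$ for some $a>0$.
\end{enumerate}
\end{thm}

Let $f\in V(J,\pi)$. The left $K_\tJ$-translates of the functions $b_j$ in \eqref{eqSection} span a finite-dimensional subspace of $\RR$. Choosing a basis $(\tilde b_j)$ of it, we get
\begin{equation}\label{eqExpand}
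f(nlk)=\sum_j\tilde\varphi_j(l)\tilde b_j(k)\qquad(n\in U_\tJ(\A),\ l\in L(\A),\ k\in K),
\end{equation}
with $\tilde\varphi_j\in\AAA^L(\pi)$. Set $E^L(f,\mu,nlk)=\sum_jE^L(\tilde\varphi_j,\mu,l)\tilde b_j(k)$. Where it converges, this is a sum over $P_J(F)\backslash P_\tJ(F)$ of left translates of a function on $G(\A)$. It is therefore a well-defined function on $G(\A)$ for all $\mu$ outside the poles.

\begin{lemma}\label{lemStages}
Let $O$ and $d$ be as in Theorem~\ref{thmLanglands}(1), for all the $\tilde\varphi_j$. There is $m_1$, independent of $g$, such that
\[\sum_{\gamma\in P_\tJ(F)\backslash G(F)}d(\mu)E^L(f,\mu,\gamma g)\,e^{(\tilde\lambda+\rho_\tJ)(H(\gamma g))}\]
converges locally uniformly for $\mu\in O$ and $\re\tilde\lambda\in m_1\rho_\tJ+C_\tJ$. Its sum is $d(\mu)E(f,\tilde\lambda+\mu,g)$ whenever $\re(\tilde\lambda+\mu)\in\rho_J+C_J$.
\end{lemma}
\begin{proof}
Choose $\tJ$-reduced representatives $x$. By \eqref{eqHeight} for $\tJ$, we have $\|H(x)\|\leq C\rho_\tJ(v(x))+C_g$. For $m_1$ large, Theorem~\ref{thmLanglands}(1) bounds the general term by a locally bounded multiple of $e^{-3\rho(v(x))}$, and this is summable. The last claim is a rearrangement of an absolutely convergent series.
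\end{proof}

Now let $\tJ=J\cup\{i\}$, and write $\lambda=\tilde\lambda+s\varpi_i$. Define
\[(M(w,\lambda)f)(nlk)=\sum_j(M(s)\tilde\varphi_j)(l)\,\tilde b_j(k).\]
For $\re s>1$, this is the usual intertwining integral of $f$ over $(U_{J'}\cap L)(\A)$. So it is a well-defined function on $G(\A)$, and it belongs to $V(J',w\pi)$. The family $(M(s)\tilde\varphi_j)_j$ stays in a finite-dimensional space, and its values for $\re s>1$ span all its values. Hence
\begin{equation}\label{eqFinite}
M(w,\lambda)f=\sum_kc_k(s)f_k' ,
\end{equation}
for finitely many $f_k'\in V(J',w\pi)$ and meromorphic functions $c_k$. When $w$ is a product of elementary moves, $M(w,\lambda)$ denotes the composite of the corresponding operators. Theorem~\ref{thmMain}(3) will hold for any choice of such a product.

By Theorem~\ref{thmLanglands}(2), there is a non-zero entire function $d=d^+d^-$ with the following properties. The functions $dc_k$, $d(s)E^L(\tilde\varphi_j,s\varpi_i)$ and $d(s)E^L(M(s)\tilde\varphi_j,sw\varpi_i)$ are entire. The factor $d^+$ is an exponential polynomial, and $d^-$ is entire without zeros in $\re s>0$.

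\begin{cor}\label{corBridge}
For $m_1$ large, the convex set
\[\mathcal B=\{\tilde\lambda+s\varpi_i\mid-2<s<2,\ \tilde\lambda\in m_1\rho_\tJ+C_\tJ\}\]
is contained in $C_J\cup C_\tJ\cup w^{-1}C_{J'}$. There is a holomorphic function on the tube over $\mathcal B$ which equals $d(s)E(f,\lambda,g)$ for $\re s>1$ and $d(s)E(M(w,\lambda)f,w\lambda,g)$ for $\re s<-1$. Both series converge absolutely in these ranges.
\end{cor}
\begin{proof}
For $m_1$ large, the parts $s>0$ and $s>1$ of $\mathcal B$ lie in $C_J$ and in $\rho_J+C_J$ respectively. The same holds for $s<0$ and $s<-1$ after applying $w$. Take the series of Lemma~\ref{lemStages} with $\mu=s\varpi_i$. For $\re s<-1$, apply the functional equation of Theorem~\ref{thmLanglands}(2) to each term and rearrange.
\end{proof}

\subsection{Continuation to the positive chamber}
We recall Bochner's theorem \cite[Th.\,2.5.10]{Hor90}: a holomorphic function on the tube over a connected open set extends to the tube over its convex hull.

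A \textbf{multiplier} for $J$ is a finite product of functions $\lambda\mapsto d(\lambda(\beta^\vee))$, where $d$ is a non-zero entire function and $\beta^\vee$ is a real coroot outside $\fa^J$. It is \textbf{tame} if each $d$ is an exponential polynomial. Elementary moves transport multipliers to multipliers and preserve tameness.

\begin{prop}\label{propChamber}
Let $m>0$. For all $J$, $\pi$ and $f\in V(J,\pi)$, there is a tame multiplier $\Pi$, independent of $g$, such that $\Pi(\lambda)E(f,\lambda,g)$ extends holomorphically to the tube over $m\rho_J+C_J$.
\end{prop}
\begin{proof}
Call this statement $(P_m)$. It holds for $m\geq1$ with $\Pi=1$. Let $0<\delta<1$ and $m\leq1$, and set $m'=(1-\delta/4)m$. We show that $(P_m)$ implies $(P_{m'})$ provided that $m'\geq C_2\sqrt\delta$. This is enough: to reach a given $m_0<1$, take $\delta$ with $C_2\sqrt\delta\leq m_0/2$ and apply this implication finitely many times.

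Let $\Pi$ be given by $(P_m)$ for $f$. Let $i$ be admissible for $J$, with move $w$, and let $\Pi_i'$ be a tame multiplier given by $(P_m)$ for all the sections $f_k'$ of \eqref{eqFinite}. Consider the convex open sets
\[O_1=m\rho_J+C_J,\qquad O_2=w^{-1}(m\rho_{J'}+C_{J'}),\qquad\mathcal B .\]
On the tubes over these sets we have three holomorphic functions. They are obtained by multiplying by $\Pi(\lambda)\Pi_i'(w\lambda)$ the function $d(s)E(f,\lambda,g)$, the function $d(s)\sum_kc_k(s)E(f_k',w\lambda,g)$, and the function of Corollary~\ref{corBridge}. The sets $O_1$ and $O_2$ are disjoint. The sets $O_1\cap\mathcal B$ and $O_2\cap\mathcal B$ are convex, and the functions agree over a non-empty open subset of each. So they glue, and Bochner's theorem extends the result to the tube over the convex hull of $O_1\cup O_2$. As $d^-$ has no zero with $\re s>0$, the function $\Pi(\lambda)\Pi_i'(w\lambda)d^+(s)E(f,\lambda,g)$ is holomorphic on the tube over
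\[\Omega_i=\mathrm{conv}(O_1\cup O_2)\cap\{s>0\}.\]
By \eqref{eqRho}, for each $m''>m$, the set $\Omega_i$ contains the point
\[\mu_i=m''(\rho_J-\varpi_i/2)=\tfrac34\,m''\rho_J+\tfrac14\,m''w^{-1}\rho_{J'} .\]

Let $\Pi_1$ be the product of $\Pi$ and of the functions $\Pi_i'(w\lambda)d^+(s)$ for all admissible $i$. It is a tame multiplier which does not depend on $g$. The sets $\Omega_i$ are convex and all contain $O_1$. By Bochner's theorem again, $\Pi_1E(f,\cdot,g)$ is holomorphic on the tube over the convex hull $\Omega$ of $O_1\cup\bigcup_i\Omega_i$.

We apply Proposition~\ref{propPrinciple} to the measure $a_f$ on $\Gamma_J$, with the form $\rho_J$, the cone $\Sigma_\delta$, the exponential polynomial $\Pi_1$, $M=1$ and the exponent $m'$. Here $D_{m'}=m'\rho_J+C_J$. Condition (1) is Proposition~\ref{propCone}, and we have just proved (2). If $v\in\Gamma_J\setminus\Sigma_\delta$ is non-zero, then $\varpi_i(v)\geq\delta\rho_J(v)$ for some admissible $i$. For $m''$ close to $m$, we get
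\[\mu_i(v)\leq m''(1-\delta/2)\rho_J(v)<m'\rho_J(v),\]
which is (3). Hence $(P_{m'})$ holds.
\end{proof}

\subsection{Continuation to the Tits cone}
\begin{proof}[Proof of Theorem~\ref{thmMain}, parts (2) and (3)]
By Proposition~\ref{propChamber}, every Eisenstein series is meromorphic on the tube over its positive chamber.

Consider the connected graph whose vertices are the cells of $\T_J$ and whose edges are the elementary moves. Choose a spanning tree. Each cell $w^{-1}C_{J'}$ then comes with a decomposition of $w$ into moves. On the tube over this cell, we consider the meromorphic function $E(M(w,\lambda)f,w\lambda,g)$. By \eqref{eqFinite}, $M(w,\lambda)f$ is a combination of finitely many sections, with coefficients which become entire after multiplication by a multiplier. For each edge of the tree, apply Corollary~\ref{corBridge} to these sections. We get a convex open set, contained in the union of the two cells and of their common facet, across which the two functions continue each other. This defines a meromorphic function on the tube over the union of the cells and of these bridges.

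Now take a finite subtree containing $C_J$, and $0<m<1$. Keep its bridges, and replace each of its cells by $w^{-1}(m\rho_{J'}+C_{J'})$. The union is open and connected. By Proposition~\ref{propChamber} and Corollary~\ref{corBridge}, a single multiplier, independent of $g$, makes our function holomorphic over this union. By Bochner's theorem, $E(f,\cdot,g)$ is meromorphic over its convex hull, with poles among the zeros of this multiplier. As the subtree grows and $m$ decreases to $0$, these hulls increase to a convex open subset of $\T_J$. This subset is dense by Lemma~\ref{lemCells}, so it is equal to $\T_J$. This proves (2).

If $w$ is an elementary move, both sides of (3) are meromorphic on the tube over $\T_J=w^{-1}\T_{J'}$. They agree over the bridge of Corollary~\ref{corBridge}, hence everywhere. The general case follows from Lemma~\ref{lemCells}.
\end{proof}

\subsection{Series induced from arbitrary automorphic forms}
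Let $f$ be a function on $G(\A)$ of the form \eqref{eqSection}, where the $\varphi_j$ are now arbitrary automorphic forms on $L_J(F)\backslash L_J(\A)$. We define $E(f,\lambda,g)$ by the same formula. This covers, for instance, the series induced from the residual spectrum of $L_J$.

We use the following theorem, due to Franke \cite{Fra} for number fields; see \cite[App.\,II]{MW} for function fields. Every automorphic form on $L=L_J$ is a finite sum of terms
\begin{equation}\label{eqFranke}
\partial\bigl(p(\mu)E^L(\psi,\mu)\bigr)\big|_{\mu=\mu_0}.
\end{equation}
Here $\psi\in\AAA^L(\pi_0)$ for a cuspidal representation $\pi_0$ of some $L_{J_0}$ with $J_0\subset J$, the point $\mu_0$ lies in $\fa_{J_0,\C}^*$, $p$ is a polynomial such that $pE^L$ is holomorphic near $\mu_0$, and $\partial$ is a differential operator in $\mu$ with constant coefficients.

We may take the $\varphi_j$ linearly independent. Write each of them in this way, and let $\mathcal E\subset\fa^*$ be the finite set of the $\re\mu_0$ which occur.

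\begin{cor}\label{corAll}
For $m$ large, $E(f,\lambda,g)$ converges absolutely on the tube over $m\rho_J+C_J$. It extends meromorphically to the tube over
\[\mathcal D=\{\lambda\in\fa_J^*\mid\lambda+\nu\in\mathring\T^*\text{ for all }\nu\in\mathcal E\}.\]
\end{cor}
\begin{proof}
Since the $\varphi_j$ are linearly independent, the $b_j$ are left invariant under $K\cap U_J(\A)$, and $f=\sum[\varphi_j,b_j]$ in the notation of \eqref{eqBracket}. So we may assume that $f=[\varphi,b]$ with $\varphi$ equal to \eqref{eqFranke}. The function $f_0=[\psi,b]$ belongs to $V(J_0,\pi_0)$, and $E^L(f_0,\mu)=[E^L(\psi,\mu),b]$.

Apply Lemma~\ref{lemStages} to $J_0\subset J$ and to a ball $O$ which contains $\mu_0$ and meets the domain of convergence of $E^L$. Take for $d$ a polynomial which cancels the poles in $O$. For $m$ large and $\re\lambda\in m\rho_J+C_J$, we have $\re(\lambda+\mu)\in\T_{J_0}$ for all $\mu\in O$. By analytic continuation, the series of that lemma equals $d(\mu)E(f_0,\lambda+\mu,g)$ on all of $O$. Near $\mu_0$ we may replace $d$ by $p$, and the convergence is still locally uniform. Differentiating term by term gives the absolute convergence, as well as the identity
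\[E(f,\lambda,g)=\partial\bigl(p(\mu)E(f_0,\lambda+\mu,g)\bigr)\big|_{\mu=\mu_0}.\]
By Theorem~\ref{thmMain}, the function $p(\mu)E(f_0,\lambda+\mu,g)$ is meromorphic near the connected set $\{\mu=\mu_0,\ \re\lambda\in\mathcal D\}$. It is holomorphic at the points of this set with $\re\lambda\in m\rho_J+C_J$. So its polar divisor cuts this set in a proper analytic subset, and its derivatives restrict to meromorphic functions there.
\end{proof}

\subsection{Some further remarks}
\begin{rque}
The cone $\T_J$ cannot be enlarged in general: for the Borel subgroup of a loop group, the series has a natural boundary (see the introduction of \cite{GMP}). For particular cusp forms the true domain can be larger, as the entire series of \cite{GMP,CLL22} show. We do not determine it here.
\end{rque}

\begin{rque}
The operators $M(w,\lambda)$ are composites of operators on finite-dimensional Levi subgroups. In agreement with Shahidi's observation \cite{Sha}, they involve no $L$-function beyond those already met for reductive groups.
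\end{rque}

\begin{rque}
Symmetrizability is used only through the invariant form, in Theorem~\ref{thmCount} and Proposition~\ref{propCone}, and to construct sections at the infinite places. We do not know whether Theorem~\ref{thmMain} holds without it.
\end{rque}

\end{document}
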